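\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{mainresult}{Theorem}
\renewcommand{\themainresult}{\Alph{mainresult}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{example}[equation]{Example}

\newcommand{\cat}[1]{\mathsf{#1}}
\newcommand{\T}{\cat{T}}
\newcommand{\StMod}{\cat{StMod}}
\newcommand{\KInj}{\cat{KInj}}
\newcommand{\Ver}{\cat{Ver}}
\newcommand{\Mod}{\cat{Mod}\,}
\newcommand{\fp}{\cat{mod}\,}
\newcommand{\one}{\mathbf{1}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
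\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sHom}{\underline{\operatorname{Hom}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\FP}{FPdim}

\title[Residue fields and regularity for finite group schemes]
{Residue fields and regularity in the stable module category of a finite group scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the homological residue fields of the stable module category of a finite group scheme $G$ over a field of characteristic $p$. Each of them admits an exact faithful tensor functor to the modules over a symmetric algebra in a higher Verlinde category $\Ver_{p^n}$. For an elementary abelian group at a general closed point, this functor is an equivalence. We prove that every residue object is compact in the corresponding stalk, so that the stable module category is residually regular, as expected by Van Rooy. We also express the Benson--Symonds growth rate of any $G$-module as a Frobenius--Perron dimension. In particular, it is a cyclotomic integer.
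\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Tensor-triangular geometry \cite{Bal05} treats a tensor-triangulated category much as one treats a commutative ring, and the stable module category of a finite group is one of its founding examples. The spectrum of this category has long been known. Its local structure has come into focus only recently: Benson, Iyengar, Krause and Pevtsova \cite{BIKP24}, and then Maillard and Šťovíček \cite{MS25} in greater generality, proved that its completions have strong generators. In this respect they resemble complete regular local rings. A regular local ring is, however, also one whose residue field is a perfect complex. In modular representation theory it has remained unclear what the residue fields are, and whether they are perfect. We answer both questions.

\subsection{Local structure in modular representation theory}

Let $G$ be a finite group scheme over a field $k$ of characteristic $p>0$. Put $R=H^*(G,k)$ and $\T=\StMod(kG)$. The Balmer spectrum of $\T^c$ is $\Proj R$. Each point $\p$ has a stalk $\T_\p$, a subcategory $\Gamma_\p\T\subset\T_\p$ of torsion objects, and a completion $(\Gamma_\p\T)^d$ formed by the dualizable torsion objects.

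There are two established substitutes for a residue field at $\p$. The first is restriction along a $\pi$-point \cite{FP07}. It is explicit, but in general it does not preserve tensor products. The second is the homological residue field of \cite{BKS19,Bal20a}. This is an abelian tensor category which receives a homological tensor functor from $\T$. It comes with a pure-injective \emph{residue object} $\kappa(\p)\in\T$, which for a commutative ring would be the usual residue field. Both are defined abstractly. They can be computed when $\p$ comes from a subgroup of order $p$; see \cite{BC21}.

\subsection{Problems about residue fields}

The first problem is to describe the homological residue fields at the remaining points.

The second is to compare two notions of regularity. In \cite{MS25}, regularity means that $\T^c$ has a strong generator. Van Rooy \cite{VR26}, following a proposal of Balmer, calls $\T$ \emph{residually regular} if each $\kappa(\p)$ is compact in $\T_\p$. On the grounds of strong generation, the introduction of \cite{VR26} states the expectation that $\StMod(kG)$ is residually regular for every finite group and every field, and leaves it open.

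The third problem looks unrelated at first. Write $\core(M)$ for the non-projective part of a finite dimensional module $M$. Benson and Symonds \cite{BS20} introduced the growth rate
\[
\gamma_G(M)=\lim_{m\to\infty}\big(\dim\core(M^{\otimes m})\big)^{1/m}.
\]
Among the questions raised in \cite{BS20,Ben24} are whether this number is an algebraic integer, whether $\gamma_G(M\otimes M^\vee)=\gamma_G(M)^2$, and which values below $2$ it takes.

\subsection{The residue field result}

The answers involve the finite symmetric tensor categories $\Ver_{p^n}$ of Benson, Etingof and Ostrik \cite{BEO23} and Coulembier \cite{Cou21}. Each has a distinguished object $V$, the image of the natural representation of $\mathrm{SL}_2$. We write $\Mod\Sym V$ for the category of modules over its symmetric algebra in the Ind-completion of $\Ver_{p^n}$.

\begin{mainresult}[see Theorem~\ref{thm:residue-field}]\label{main:field}
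For each $\p\in\Proj R$ there are $n\ge1$ and a coproduct preserving, homological, symmetric monoidal functor
\[
\Psi_\p\colon\StMod(kG)\longrightarrow\Mod\Sym V,\qquad V\in\Ver_{p^n},
\]
defined over an algebraically closed extension of $k$, which induces an exact faithful functor on the homological residue field at $\p$.

Suppose that $k$ is algebraically closed, that $G$ is elementary abelian of rank $n$, and that $\p$ is a closed point coming from no proper subgroup. Then the homological residue field at $\p$ is tensor equivalent to $\Mod\Sym V$.
\end{mainresult}

The functor $\Psi_\p$ kills the same modules as a $\pi$-point at $\p$, so it is a monoidal replacement for that $\pi$-point. Reducing modulo the nilpotent augmentation ideal of $\Sym V$ gives a symmetric monoidal functor $\Phi_\p\colon\T^c\to\Ver_{p^n}$.

\subsection{The regularity result}

Combining Theorem~\ref{main:field} with the compactness criterion of \cite{MS25}, we confirm Van Rooy's expectation and extend it to group schemes and to lattices.

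\begin{mainresult}[see Theorem~\ref{thm:regular} and Corollary~\ref{cor:lattices}]\label{main:regular}
For every finite group scheme $G$ over a field $k$, the categories $\StMod(kG)$ and $\KInj(kG)$ are residually regular. So is the category $\cat{Rep}(G,S)$ of \cite{BBIKP23}, for every finite flat group scheme $G$ over a regular Noetherian ring $S$.
\end{mainresult}

This covers the representation-theoretic examples listed in \cite{MS25}. We do not decide whether strong generation implies residual regularity for an arbitrary Noetherian tensor-triangulated category.

\subsection{The growth result}

Compactness of the residue objects lets us pass from local to global estimates for tensor powers. Let $N$ be the largest integer such that $G$ acquires, over some extension field, a subgroup scheme of order $p^N$ which embeds in $\Ga$. For a finite group, $N$ is the $p$-rank.

\begin{mainresult}[see Theorem~\ref{thm:growth} and Corollary~\ref{cor:growth}]\label{main:growth}
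Every finite dimensional non-projective $kG$-module $M$ satisfies
\[
\gamma_G(M)=\max_{\p\in\Proj R}\FP\Phi_\p(M).
\]
Consequently:
\begin{enumerate}[label=(\alph*)]
\item $\gamma_G(M)$ belongs to $\mathbb{Z}[2\cos(\pi/p^N)]$;
\item $\gamma_G(M\otimes M^\vee)=\gamma_G(M)^2$;
\item if $1<\gamma_G(M)<2$, then $\gamma_G(M)=2\cos(\pi/p^j)$ for some $j\le N$.
\end{enumerate}
\end{mainresult}

The idea of restricting tilting modules of $\mathrm{SL}_2$ to elementary abelian subgroups is not ours. It is used in \cite{Ben24} to compute $\gamma_G$ for two-dimensional modules. The closest earlier work is by Coulembier and Flake \cite{CF24}, who relate these restrictions to $\Ver_{p^n}$. They conjecture that tensoring any module with the relevant Steinberg module gives a restricted tilting module, a statement contained in Corollary~\ref{cor:ideal} below. Their motivation was the conjecture of \cite{BEO23} on fibre functors, whose finite case is the subject of the recent preprint \cite{OAI26}. We use nothing from that preprint and have not compared Section~\ref{sec:additive} with it, so we claim no priority for Corollary~\ref{cor:ideal}.

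\subsection{The structure of the article}

\begin{itemize}
\item Section~\ref{sec:prelim} states the results that we take from the literature.
\item Section~\ref{sec:additive} constructs the residue functor for a finite subgroup scheme of $\Ga$ at one particular point, and proves a Künneth formula for it.
\item Section~\ref{sec:general} shows that every point of every finite group scheme arises in this way, and proves Theorems~\ref{main:field} and~\ref{main:regular}.
\item Section~\ref{sec:consequences} extends the residue functors to the completions, proves Theorem~\ref{main:growth}, and ends with an example.
\end{itemize}

\section{Preliminaries on the tensor-triangulated setting}\label{sec:prelim}

We keep the notation $G$, $k$, $R$ and $\T$. We write $\sHom$ for stable homomorphisms of degree zero and $\sHom^*$ for the graded group. Ideals of $R$ are homogeneous and $R$-modules are graded.

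\subsection{Stalks and strong generation}

The thick tensor ideals of $\T^c$ correspond, through cohomological support, to the specialization closed subsets of $\Proj R$; see \cite{FP07,BIKP18}. For such a subset $W$ we write $\T^c_W$ for the corresponding ideal. The stalk $\T_\p$ is the category of $\p$-local objects, and $\Gamma_\p\T$ consists of those which are also $\p$-torsion. Any non-zero object of $(\Gamma_\p\T)^c=(\T_\p)^c\cap\Gamma_\p\T$ generates this category as a thick tensor ideal.

\begin{proposition}\label{prop:strict}
An object $X\in\T_\p$ is compact if and only if $\sHom^*(c,X)$ is a finitely generated $R_\p$-module for each $c\in\T^c$.
\end{proposition}

\begin{proof}
The category $\KInj(kG)$ is Noetherian over $R$ by \cite{FS97}, and the sum of the simple modules strongly generates its compact objects. Both properties pass to the localization $\T_\p$, with $R_\p$ in place of $R$. Now apply \cite[Proposition~2.21]{MS25}. It says that in a Noetherian tensor-triangulated category with a strong generator, the compact objects are exactly those whose Hom-modules from all compact objects are finitely generated.
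\end{proof}

\subsection{Homological residue fields}\label{subsec:homological}

We recall the following from \cite{BKS19,Bal20a}. Let $\cat{C}$ be a rigidly-compactly generated tensor-triangulated category. The restricted Yoneda functor $\cat{C}\to\Mod\cat{C}^c$, $X\mapsto\hat X$, is monoidal for the Day convolution. Every object of the abelian subcategory $\fp\cat{C}^c$ of finitely presented modules has the form $\im\hat f$ for a map $f$ in $\cat{C}^c$.

A \emph{homological prime} is a maximal proper Serre tensor ideal $\cat{B}\subset\fp\cat{C}^c$. It lies over the Balmer prime $\{c\mid\hat c\in\cat{B}\}$. Its \emph{homological residue field} is the quotient $\Mod\cat{C}^c/\Loc(\cat{B})$, a locally coherent category whose finitely presented part is $\fp\cat{C}^c/\cat{B}$. The injective objects of the quotient correspond to the pure-injective objects $E\in\cat{C}$ with $\Hom(\cat{B},\hat E)=0$. The \emph{residue object} $\kappa(\cat{B})$ is the one which corresponds to the injective hull of the unit.

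\begin{definition}[\cite{VR26}]
The category $\cat{C}$ is \emph{residually regular} if over each Balmer prime $\mathcal{P}$ there is a homological prime $\cat{B}$ such that $\kappa(\cat{B})$ is compact in the stalk $\cat{C}/\Loc(\mathcal{P})$.
\end{definition}

In that case $\cat{B}$ is the only homological prime over $\mathcal{P}$, by \cite[\S2]{VR26}. We will also need the following functoriality.

\begin{lemma}[{\cite[Lemma~5.6 and Theorem~5.10]{Bal20b}}]\label{lemma:balmer}
Let $F\colon\cat{C}\to\cat{C}'$ be a coproduct preserving tensor-exact functor with right adjoint $F_*$. The preimage $\cat{B}$ of a homological prime $\cat{B}'$ is a homological prime, and $\kappa(\cat{B})$ is a summand of $F_*\kappa(\cat{B}')$.
\end{lemma}

\subsection{\texorpdfstring{$\pi$}{pi}-points}\label{subsec:pi}

A \emph{$\pi$-point} of $G$ over an extension field $K$ is a flat algebra map $\alpha\colon K[s]/(s^p)\to KG$ which factors through the group algebra of an abelian unipotent subgroup scheme. Restriction in cohomology associates with $\alpha$ a $K$-valued point of $\Proj R$. We use three facts.

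\begin{enumerate}[label=(P\arabic*)]
\item\label{P:support} Let $\p$ be the prime of $\alpha$ and $M$ a finite dimensional module. Then $\alpha^*(K\otimes M)$ is free if and only if $M_\p=0$ \cite{FP07}.
\item\label{P:quasi} If $k$ is algebraically closed, every closed point of $\Proj R$ is given by a $\pi$-point over $k$ which factors through a subgroup scheme $\mathcal{E}\cong\mathbb{G}_{a(a)}\times(\mathbb{Z}/p)^b$ \cite[\S4]{FP05}.
\item\label{P:rank} For such $\mathcal{E}$ we have $k\mathcal{E}\cong k[x_1,\dots,x_{a+b}]/(x_i^p)$. Let $J$ be the radical. The $\pi$-points over $k$ are given by the elements $s\in J\setminus J^2$. The associated point of $\Proj H^*(\mathcal{E},k)$ depends only on the line spanned by $s$ in $J/J^2$ \cite{Car83,FP05}.
\end{enumerate}

\subsection{Tilting modules and Verlinde categories}\label{subsec:ver}

Assume here that $k$ is algebraically closed. Let $V$ be the natural representation of $\mathrm{SL}_2$ and put $S^j=\Sym^jV$, with $S^{-1}=0$. These are the costandard modules. Let $T(i)$ be the indecomposable tilting module of highest weight $i$. It is self-dual and defined over $\mathbb{F}_p$. Tilting modules are closed under tensor products, $T(i+j)$ is a summand of $T(i)\otimes V^{\otimes j}$, and $\Ext^1_{\mathrm{SL}_2}(T(i),S^j)=0$. If $j+1=ap^m$ with $1\le a\le p$, then $S^j$ is simple by Steinberg's tensor product theorem, so $S^j=T(j)$. For all of this see \cite{Jan03}.

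Fix $n\ge1$ and put $q=p^n$ and $r=p^{n-1}$. By \cite{BEO23,Cou21} there is a finite symmetric tensor category $\Ver_q$ with the following properties.

\begin{enumerate}[label=(V\arabic*)]
\item\label{V:full} Let $\cat{Tilt}_q$ be the category of tilting modules, modulo the maps which factor through sums of $T(i)$ with $i\ge q-1$. It is a full symmetric monoidal subcategory of $\Ver_q$.
\item\label{V:proj} The indecomposable projective objects of $\Ver_q$ are the $T(i)$ with $r-1\le i\le q-2$.
\item\label{V:dim} We have $\FP V=2\cos(\pi/q)$, and the Frobenius--Perron dimension of every object lies in $\mathbb{Z}[2\cos(\pi/q)]$.
\end{enumerate}

As in any finite tensor category, the unit $\one$ is simple, tensoring with a non-zero object is exact and faithful, and the projective objects form a tensor ideal $\cat{P}$. The function $\FP$ is additive on short exact sequences, multiplicative, invariant under duality, and at least $1$ on non-zero objects. The fusion rules of $\Ver_q$ do not depend on $k$. We identify $\operatorname{Ind}\Ver_q$ with the category of $k$-linear functors from $\cat{P}^{\mathrm{op}}$ to vector spaces.

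\section{Finite subgroup schemes of the additive group}\label{sec:additive}

Throughout this section, $k$ is algebraically closed and $U\subset\Ga$ is a subgroup scheme of order $q=p^n>1$. Thus $k[U]$ is the quotient of $k[t]$ by a polynomial of degree $q$. The group algebra $kU$ is commutative and local, so $k$ generates $\StMod(kU)$.

We embed $\Ga$ in $\mathrm{SL}_2$ so that $t$ acts on a basis $x,y$ of $V$ by $u(t)x=x+ty$ and $u(t)y=y$. There is an exact sequence of $\Ga$-modules
\begin{equation}\label{eq:basic}
0\to k\to V\xrightarrow{\ \varepsilon\ }k\to0,\qquad\varepsilon(x)=1,\quad\varepsilon(y)=0.
\end{equation}
We write $\varepsilon^j\colon S^j\to k$ for the induced map, which reads off the coefficient of $x^j$. We put $r=q/p$ and $\St=S^{r-1}=T(r-1)$. An $\mathrm{SL}_2$-module and its restriction to $U$ are denoted by the same symbol.

\subsection{The Steinberg point}

\begin{lemma}\label{lemma:steinberg}
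The $kU$-module $S^{q-1}$ is free of rank one. There is an element $s\in kU$ such that:
\begin{enumerate}[label=(\alph*)]
\item\label{item:st-point} $s^p=0$, the algebra $kU$ is free over $k[s]/(s^p)$, and $\St\cong kU/(s)$;
\item\label{item:st-values} in $k[U]$ we have $s\cdot t^{p^j}=0$ for $j<n-1$, and $s\cdot t^r=1$.
\end{enumerate}
Moreover, $\Sigma\St\cong S^{q-r-1}$ and $\Sigma^2\St\cong\St$ in $\StMod(kU)$. In particular, every shift of $\St$ is stably isomorphic to a tilting module.
\end{lemma}

\begin{proof}
Substituting $x=t$ and $y=1$ identifies $S^j$ with the polynomials in $t$ of degree at most $j$, on which $\Ga$ acts by translation. Hence $S^{q-1}\cong k[U]$, which is free of rank one.

The Hasse derivative $\partial(t^m)=\binom{m}{r}t^{m-r}$ commutes with translations. It therefore acts on $S^{q-1}$ as an element $s\in kU$. By Lucas' theorem,
\[
\partial(t^{ar+b})=a\,t^{(a-1)r+b}\qquad(0\le a<p,\ 0\le b<r).
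\]
This gives \ref{item:st-values} and shows that $S^{q-1}$ is free over $k[s]/(s^p)$. It also shows that
\[
\ker\partial=\im\partial^{p-1}=S^{r-1},\qquad\im\partial=\ker\partial^{p-1}=S^{q-r-1}.
\]
Part \ref{item:st-point} and the formulas for the shifts follow. Finally, $S^{q-r-1}$ is tilting because $q-r=(p-1)p^{n-1}$.
\end{proof}

\begin{definition}
We call $s$ the \emph{Steinberg $\pi$-point} of $U\subset\Ga$.
\end{definition}

\subsection{The comparison functor}

For $i\ge q-1$ the module $T(i)$ is a summand of $S^{q-1}\otimes V^{\otimes(i-q+1)}$, so it is projective over $kU$. Restriction thus induces a symmetric monoidal functor $\cat{Tilt}_q\to\StMod(kU)$. By \ref{V:full} and \ref{V:proj}, it is defined on the projective objects of $\Ver_q$.

\begin{construction}\label{constr:psi}
For a $kU$-module $M$, define $\Psi M\in\operatorname{Ind}\Ver_q$ by
\[
\Hom(P,\Psi M)=\sHom(P,M)\qquad(P\in\cat{P}).
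\]
The functor $\Psi$ is homological and preserves coproducts. It sends finite dimensional modules to objects of finite length.

The tensor product of $\operatorname{Ind}\Ver_q$ preserves colimits. So a map $X\otimes Y\to Z$ is the same as a family of bilinear maps
\[
\Hom(P,X)\times\Hom(Q,Y)\to\Hom(P\otimes Q,Z),
\]
natural in $P,Q\in\cat{P}$. The tensor product of stable maps therefore defines $\Psi M\otimes\Psi N\to\Psi(M\otimes N)$. Restriction of morphisms defines $T\to\Psi T$ for $T\in\cat{Tilt}_q$, and in particular $\one\to\Psi k$. These maps make $\Psi$ lax symmetric monoidal, since the tensor product of stable maps is associative, symmetric and unital.

Hence $A=\Psi k$ is a commutative algebra in $\Ver_q$, the functor $\Psi$ takes values in $\Mod A$, and there are natural maps
\[
\mu_{M,N}\colon\Psi M\otimes_A\Psi N\longrightarrow\Psi(M\otimes N).
\]
\end{construction}

\begin{lemma}\label{lemma:projection}
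For a tilting module $T$ and any $M$, the map $T\otimes\Psi M\to\Psi(T\otimes M)$ is invertible. Hence $\Psi T\cong T\otimes A$, and $\mu_{T,M}$ is invertible.
\end{lemma}

\begin{proof}
For $P\in\cat{P}$, the object $T^\vee\otimes P$ is again in $\cat{P}$. On $\Hom(P,-)$ the map in question is the composite
\[
\Hom(P,T\otimes\Psi M)\cong\Hom(T^\vee\otimes P,\Psi M)=\sHom(T^\vee\otimes P,M)\cong\sHom(P,T\otimes M).\qedhere
\]
\end{proof}

\subsection{The image of the unit}

Applying $\Psi$ to \eqref{eq:basic} gives an exact sequence of $A$-modules
\begin{equation}\label{eq:koszul}
A\longrightarrow V\otimes A\xrightarrow{\ \Psi\varepsilon\ }A.
\end{equation}
Let $I\subset A$ be the image of $\Psi\varepsilon$. The next statement is the key point of the section.

\begin{proposition}\label{prop:local}
We have $I^{q-1}=0$ and $A/I\cong\one$. The map $V\to A$ given by $\varepsilon$ induces an isomorphism $\Sym V\cong A$ of algebras in $\Ver_q$.
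\end{proposition}

\begin{proof}
The map $\varepsilon^{\otimes(q-1)}$ factors through the projective module $S^{q-1}$, so $I^{q-1}=0$. As $0<\dim\St<q$, the module $\St$ is not projective, and hence $\sHom(\St,k)\ne0$. So $A\ne0$, and then $A/I\ne0$ by nilpotence.

Since $\one$ is simple, it remains for the first claim to show that $\one\to A/I$ is surjective. Let $P=T(i)$ with $i\le q-2$, and let $f\colon P\to k$ be $U$-linear. We must write $f$ as the sum of an $\mathrm{SL}_2$-linear map and a map which factors $U$-linearly through $\varepsilon$.

The weights of $P$ lie between $-i$ and $i$, and the coefficient of $t^j$ in $u(t)$ shifts weights by $2j$. So for $v\in P$, the polynomial $f(u(t)v)-f(v)$ has degree at most $i<q$. It vanishes in $k[U]$, hence it is zero. Thus $f$ is $\Ga$-linear.

The diagonal torus normalizes $\Ga$. Splitting $f$ into weight components, we may therefore assume that it is a map from $P$ to a character of the Borel subgroup. By Frobenius reciprocity, $f=\varepsilon^j\circ g$ for some $j\ge0$ and some $\mathrm{SL}_2$-linear map $g\colon P\to S^j$. If $j=0$, then $f$ is $\mathrm{SL}_2$-linear. If $j\ge1$, consider the exact sequence
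\[
0\to S^{j-2}\to V\otimes S^{j-1}\to S^j\to0.
\]
As $\Ext^1_{\mathrm{SL}_2}(P,S^{j-2})=0$, the map $g$ lifts to $V\otimes S^{j-1}$. So $f$ factors through $\varepsilon\otimes\varepsilon^{j-1}$, and hence through $\varepsilon$. This proves that $A/I\cong\one$.

Now put $B=\Sym V$, formed in $\operatorname{Ind}\Ver_q$, and let $B^+$ be its augmentation ideal. By what we have shown, $B\to A$ is surjective and its kernel $L$ lies in $B^+$. The algebra $B$ is the quotient of the tensor algebra by the relation $\one=\Lambda^2V\to V\otimes V$. So $B^+$ is the cokernel of $B\to V\otimes B$. After tensoring with $A$, this map becomes the first map of \eqref{eq:koszul}, up to sign. Hence $B^+/LB^+=B^+\otimes_BA$ maps isomorphically to $I=B^+/L$. It follows that $L=LB^+\subset\bigcap_m(B^+)^m=0$.
\end{proof}

\subsection{The Künneth formula}

\begin{theorem}\label{thm:kunneth}
Let $M$ and $N$ be $kU$-modules.
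\begin{enumerate}[label=(\alph*)]
\item\label{item:monoidal} The $A$-module $\Psi M$ is flat and $\mu_{M,N}$ is invertible. Thus $\Psi\colon\StMod(kU)\to\Mod A$ is symmetric monoidal.
\item\label{item:ff} If $M$ is finite dimensional and $P\in\cat{P}$, then $\Psi$ induces a bijection
\[
\sHom(P\otimes M,N)\longrightarrow\Hom_A(\Psi(P\otimes M),\Psi N).
\]
\item\label{item:kernel} We have $\Psi M=0$ if and only if $M$ is free over $k[s]/(s^p)$, if and only if $\St\otimes M$ is projective.
\end{enumerate}
\end{theorem}

\begin{proof}
We begin with flatness. By Lemma~\ref{lemma:projection}, tensoring \eqref{eq:koszul} over $A$ with $\Psi M$ gives the sequence $\Psi M\to\Psi(V\otimes M)\to\Psi M$. This is exact because $\Psi$ is homological. As $I$ is the cokernel of the first map in \eqref{eq:koszul}, the map $I\otimes_A\Psi M\to\Psi M$ is injective. In other words, $\Tor_1^A(\one,\Psi M)=0$. If $Y$ is a module over $A/I=\one$, then
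\[
\Tor_1^A(Y,\Psi M)\cong Y\otimes\Tor_1^A(\one,\Psi M)=0.
\]
Since $I$ is nilpotent, every $A$-module has a finite filtration with such quotients $Y$. So $\Psi M$ is flat.

For fixed $M$, the source and the target of $\mu_{M,N}$ are now coproduct preserving homological functors of $N$. As $k$ generates $\StMod(kU)$, it suffices to treat $N=\Sigma^ik$. Invertibility may be tested after tensoring with the non-zero object $\St$ of $\Ver_q$. By Lemma~\ref{lemma:projection}, this replaces $N$ with $\Sigma^i\St$. That is a tilting module by Lemma~\ref{lemma:steinberg}, so Lemma~\ref{lemma:projection} applies once more. This proves \ref{item:monoidal}.

For $M=k$, part \ref{item:ff} is the definition of $\Psi$, since
\[
\Hom_A(P\otimes A,\Psi N)=\Hom(P,\Psi N)=\sHom(P,N).
\]
By \ref{item:monoidal}, the $A$-module $\Psi M$ is dualizable with dual $\Psi(M^\vee)$. So the general case follows on replacing $N$ with $M^\vee\otimes N$.

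For \ref{item:kernel}, Lemma~\ref{lemma:steinberg} and the Eckmann--Shapiro lemma give
\[
\sHom^*(k,\St\otimes M)\cong\sHom^*(\St,M)\cong\sHom^*_{k[s]/(s^p)}(k,M).
\]
If $\Psi M=0$, these groups vanish in degree zero, which forces $M$ to be free over $k[s]/(s^p)$. If $M$ is free, they vanish in all degrees, so $\St\otimes M$ is projective. If $\St\otimes M$ is projective, then $\St\otimes\Psi M=0$, and so $\Psi M=0$.
\end{proof}

We put $\Phi M=\one\otimes_A\Psi M$. The functor $\Phi$ is symmetric monoidal, though in general not homological. Since $I$ is nilpotent and generated by $V$, the object $\Phi M$ is zero, or of finite length, exactly when $\Psi M$ is.

\begin{corollary}\label{cor:ideal}
Let $M$ be a finite dimensional $kU$-module.
\begin{enumerate}[label=(\alph*)]
\item\label{item:tilting} Let $P\in\cat{P}$ and put $Q=P\otimes\Phi M\in\cat{P}$. Then $P\otimes M\cong Q$ in $\StMod(kU)$.
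\item\label{item:maps} A map $f\colon M\to N$ satisfies $\Psi f=0$ if and only if $\St\otimes f$ is stably zero.
\end{enumerate}
\end{corollary}

\begin{proof}
The $A$-module $\Psi(P\otimes M)$ represents the exact functor $\Hom(P,\Psi(M^\vee)\otimes_A-)$, so it is projective. So is $\Psi Q=Q\otimes A$. Both reduce to $Q$ modulo the nilpotent ideal $I$, hence they are isomorphic. By Theorem~\ref{thm:kunneth}\ref{item:ff}, the isomorphism and its inverse lift to mutually inverse stable maps. This proves \ref{item:tilting}.

By the same theorem, $\St\otimes f$ vanishes if and only if $\St\otimes\Psi f$ does. This gives \ref{item:maps}, because tensoring with $\St$ is faithful.
\end{proof}

\section{Residue fields at an arbitrary prime}\label{sec:general}

We return to an arbitrary finite group scheme $G$.

\subsection{Every point is a Steinberg point}

\begin{proposition}\label{prop:all-points}
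Assume that $k$ is algebraically closed. Every closed point of $\Proj R$ is given by the Steinberg $\pi$-point of a subgroup scheme $U\subset G$, for a suitable embedding $U\subset\Ga$.
\end{proposition}

\begin{proof}
By \ref{P:quasi} we may assume that $G=\mathcal{E}$. Let $W\subset k[\mathcal{E}]$ be the space of primitive elements, with the Frobenius map $Fw=w^p$. Then $k[\mathcal{E}]$ is the restricted enveloping algebra of the abelian Lie algebra $(W,F)$, and $W$ is dual to $J/J^2$. By \ref{P:rank}, our point is described by a hyperplane $H\subset W$. We have to find a Steinberg $\pi$-point whose annihilator in $W$ is $H$.

Let $W'$ be the largest $F$-stable subspace of $H$. It generates a Hopf ideal, which defines a subgroup scheme $U$ of order $p^n$ with $n=\dim W/W'\ge1$. Replacing $W$ and $H$ with their quotients by $W'$, we may assume that $H$ contains no non-zero $F$-stable subspace.

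Write $H=\ker\ell$. As $k$ is perfect, each map $w\mapsto\ell(F^jw)^{1/p^j}$ is linear. So there is a non-zero $t\in W$ with
\[
t,\,Ft,\,\dots,\,F^{n-2}t\in H.
\]
Suppose that $F^jt$ lay in the span of $t,\dots,F^{j-1}t$ for some $1\le j\le n-1$. That span would be a non-zero $F$-stable subspace of $H$, which is excluded. Hence $t,\dots,F^{n-1}t$ is a basis of $W$, and its first $n-1$ members span $H$.

In particular, $t$ generates $k[U]$, so it defines an embedding $U\subset\Ga$. By Lemma~\ref{lemma:steinberg}\ref{item:st-values}, the annihilator of its Steinberg $\pi$-point is $H$.
\end{proof}

\subsection{The residue functors}

\begin{construction}\label{constr:general}
Let $k$ be arbitrary and $\p\in\Proj R$. Let $K_0$ be the residue field of the scheme $\Proj R$ at $\p$, and let $\bar K$ be an algebraic closure of $K_0$. The tautological $\bar K$-valued point is a closed point of $\Proj H^*(G_{\bar K},\bar K)$. By Proposition~\ref{prop:all-points}, it is given by the Steinberg $\pi$-point of some $U_{\bar K}\subset G_{\bar K}$ of order $q=p^n$. This subgroup scheme and its embedding in $\Ga$ descend to a \emph{finite} extension $K$ of $K_0$, say $U\subset G_K$. Let
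\[
\rho\colon\T\to\StMod(KU),\qquad X\mapsto K\otimes_kX,
\]
and define
\[
\Psi_\p(X)=\Psi(\bar K\otimes_K\rho X),\qquad\Phi_\p(X)=\Phi(\bar K\otimes_K\rho X).
\]
The right adjoint $\rho_*$ of $\rho$ satisfies the projection formula $X\otimes\rho_*Y\cong\rho_*(\rho X\otimes Y)$.
\end{construction}

The tilting modules and the element $s$ are defined over $K$. Projectivity of a $KU$-module, and stable vanishing of a map from a finite dimensional one, can be tested over $\bar K$. By the Noether--Deuring theorem, so can stable isomorphism of finite dimensional modules. We may therefore use Theorem~\ref{thm:kunneth}\ref{item:kernel} and Corollary~\ref{cor:ideal} for $KU$-modules.

As $\Psi_\p$ is homological and monoidal, it extends to an exact monoidal functor $\fp\T^c\to\fp A$. We denote the kernel by $\cat{B}_\p$. Thus $\im\hat f\in\cat{B}_\p$ if and only if $\Psi_\p f=0$.

\begin{theorem}\label{thm:residue-field}
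The ideal $\cat{B}_\p$ is a homological prime over $\p$, so $\Psi_\p$ induces an exact faithful tensor functor from its homological residue field to $\Mod\Sym V$. This functor is an equivalence if $k=\bar K$ and $U=G$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:kunneth}\ref{item:kernel} and \ref{P:support}, a compact object $c$ satisfies $\hat c\in\cat{B}_\p$ if and only if $c_\p=0$. In particular, $\cat{B}_\p$ is proper.

To prove maximality, let $\cat{B}\supsetneq\cat{B}_\p$ be a Serre tensor ideal. Choose $f\colon a\to b$ with $\im\hat f\in\cat{B}\setminus\cat{B}_\p$. Its adjoint $k\to a^\vee\otimes b$ generates the same tensor ideal of morphisms, so we may assume that $a=k$. Form a triangle
\[
c\xrightarrow{\ g\ }k\xrightarrow{\ f\ }b\longrightarrow\Sigma c.
\]
As $\Psi_\p f\ne0$, the image of $\Psi_\p g$ is a proper ideal of $A$. It lies in $I$ by Proposition~\ref{prop:local}, whence $\Psi_\p(g^{\otimes q})=0$. So $g^{\otimes q}$ vanishes in $\fp\T^c/\cat{B}$. In that quotient $g$ is an epimorphism, and hence so is $g^{\otimes q}$. Therefore $\hat k\in\cat{B}$. This proves the first claim, since faithfulness can be checked on finitely presented objects.

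Suppose that $k=\bar K$ and $U=G$. Let $\cat{P}_U\subset\T^c$ be the full subcategory on the restrictions of objects of $\cat{P}$. By Theorem~\ref{thm:kunneth}\ref{item:ff} and the nilpotence of $I$, the functor $\Psi$ identifies $\cat{P}_U$ with the projective objects of $\fp A$. So $\fp A\simeq\fp\cat{P}_U$, and our functor is the restriction $\fp\T^c\to\fp\cat{P}_U$. It is exact and has a fully faithful left adjoint. Hence it is the quotient by its kernel.
\end{proof}

In the situation of the second part of Theorem~\ref{main:field}, Construction~\ref{constr:general} necessarily gives $k=\bar K$ and $U=G$. That theorem is thus proved once we know that $\cat{B}_\p$ is the only homological prime over $\p$. This follows from Theorem~\ref{thm:regular} below and the uniqueness recalled in \S\ref{subsec:homological}.

\subsection{Compactness of the residue objects}

We keep the notation of Construction~\ref{constr:general}. The following lemma is where strong generation and the finiteness of $K/K_0$ are used.

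\begin{lemma}\label{lemma:compact}
For every $KU$-module $Y$, the object $\rho_*(\St\otimes Y)$ belongs to $\Gamma_\p\T$. It is compact there if and only if $\sHom(\St\otimes\rho c,Y)$ is finite dimensional over $K$ for each $c\in\T^c$.
\end{lemma}

\begin{proof}
Let $\m\subset R_K=H^*(G_K,K)$ be the prime of the Steinberg $\pi$-point. It is a $K$-rational point lying over $\p$. Consider the action of a homogeneous element $a\in R_K$ on $\St$. By Theorem~\ref{thm:kunneth}\ref{item:kernel} and \ref{P:support}, applied to the cone of $a$, this action is invertible exactly when $a\notin\m$. If $a\in\m$, it is nilpotent, because $\St$ is finite dimensional, indecomposable and periodic.

Consequently, for $c\in\T^c$ the graded module
\[
H=\sHom^*(c,\rho_*(\St\otimes Y))\cong\sHom^*(\St\otimes\rho c,Y)
\]
is a module over $(R_K)_\m/\m^j$, for some $j$ independent of $c$. So it is $\p$-local and $\p$-torsion, which is the first claim.

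The graded residue fields of $\p$ and $\m$ contain units of non-zero degree, and their degree zero parts are $K_0$ and $K$. Hence the second is a finite extension of the first. It follows that $H$ is finitely generated over $R_\p$ if and only if it has finite length over $(R_K)_\m$, and this happens if and only if it is degreewise finite dimensional over $K$. We conclude by Proposition~\ref{prop:strict}.
\end{proof}

We put
\[
e_i=\rho_*T(i)\quad(r-1\le i\le q-2),\qquad E=\rho_*(\St^\vee\otimes\St).
\]

\begin{proposition}\label{prop:finite-family}
The objects $e_i$ and $E$ are non-zero compact objects of $\Gamma_\p\T$. Let $M$ be a finite dimensional $kG$-module, and write $\Phi_\p(M)\otimes T(i)\cong\bigoplus_jT(j)^{a_{ij}}$ in $\Ver_q$. Then
\[
M\otimes e_i\cong\bigoplus_je_j^{\,a_{ij}}.
\]
\end{proposition}

\begin{proof}
Each $T(i)$ in this range is a summand of $\St\otimes V^{\otimes(i-r+1)}$, so compactness follows from Lemma~\ref{lemma:compact}. The modules $T(i)$ and $\St^\vee\otimes\St$ are not killed by $\Psi$. They are therefore not projective, and so have non-zero Tate cohomology. By adjunction, so do $e_i$ and $E$. The last claim is the projection formula combined with Corollary~\ref{cor:ideal}\ref{item:tilting}.
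\end{proof}

\begin{theorem}\label{thm:regular}
The residue object $\kappa(\p)=\kappa(\cat{B}_\p)$ is a summand of $E$, and hence is compact in $\T_\p$. The categories $\StMod(kG)$ and $\KInj(kG)$ are residually regular.
\end{theorem}

\begin{proof}
We have $\sHom(X,E)\cong\sHom(\St\otim\rho X,\St)$ for all $X\in\T$. By Tate duality, this is the $K$-dual of a coproduct preserving homological functor of $X$. It therefore vanishes on phantom maps. So $E$ is pure-injective, and $\hat E$ is injective in $\Mod\T^c$.

Suppose that $\im\hat f\in\cat{B}_\p$, where $f\colon a\to b$. Then $\St\otimes\rho f=0$ by Corollary~\ref{cor:ideal}\ref{item:maps}, so every map $b\to E$ kills $f$. As $\hat E$ is injective, $\Hom(\im\hat f,\hat E)=0$. Thus $E$ corresponds to an injective object of the homological residue field.

The coevaluation of $\St$ gives a map $\eta\colon k\to E$. A map $f\colon c\to k$ in $\T^c$ satisfies $\eta f=0$ if and only if $\St\otimes\rho f=0$, that is, if and only if $\im\hat f\in\cat{B}_\p$. So $\ker\hat\eta\in\Loc(\cat{B}_\p)$, and $\eta$ becomes a monomorphism in the homological residue field. The injective hull of the unit is therefore a summand of the image of $E$. Hence $\kappa(\p)$ is a summand of $E$, and it is compact by Proposition~\ref{prop:finite-family}.

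The category $\StMod(kG)$ is a finite localization of $\KInj(kG)$, so the two have the same stalks and residue objects over $\Proj R$. The only further point of the spectrum of $\KInj(kG)$ is the image of the point of $\cat{D}(k)$ under the forgetful functor. By Lemma~\ref{lemma:balmer}, it has a residue object which is a summand of $k[G]$, and so is compact.
\end{proof}

\begin{corollary}\label{cor:lattices}
If $G$ is a finite flat group scheme over a regular Noetherian ring $S$, then $\cat{Rep}(G,S)$ is residually regular.
\end{corollary}

\begin{proof}
Let $\mathcal{P}$ be a Balmer prime. Localizing $S$, we may assume that $S$ is local with residue field $k$ and that $\mathcal{P}$ lies over the maximal ideal. Consider the base change functor $F\colon\cat{Rep}(G,S)\to\KInj(kG_k)$. By \cite{BBIKP23}, it induces a homeomorphism from the spectrum of its target onto the closed fibre of the spectrum of its source. Let $\p$ be the point corresponding to $\mathcal{P}$. The stalk at $\p$ is then the quotient by the localizing ideal generated by $F(\mathcal{P})$. So $F_*$ commutes with the localizations to the two stalks.

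Since $S$ is regular, the compact objects of $\cat{Rep}(G,S)$ form the category $\cat{D}^{\mathrm{b}}(\fp SG)$. Hence the restriction of scalars $F_*$ preserves compact objects, and so does the functor it induces on stalks. Now apply Lemma~\ref{lemma:balmer} and Theorem~\ref{thm:regular}. If $k$ has characteristic zero, then $kG_k$ is semisimple and the unit is a compact residue object, so the same argument applies.
\end{proof}

\section{Consequences of residual regularity}\label{sec:consequences}

\subsection{The residue functor on the completion}

The residue field of a local ring is also that of its completion. The same is true here, and the residue functor detects which torsion objects belong to the completion. This is a monoidal counterpart of the criterion by $\pi$-points in \cite[Theorem~1.1]{BIKP24}.

\begin{proposition}
The following are equivalent for $X\in\Gamma_\p\T$:
\begin{enumerate}[label=(\roman*)]
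\item\label{item:d-dual} $X$ is dualizable in $\Gamma_\p\T$;
\item\label{item:d-compact} $\kappa(\p)\otimes X$ is compact in $\Gamma_\p\T$;
\item\label{item:d-finite} $\Phi_\p X$ has finite length.
\end{enumerate}
Moreover, $\Phi_\p$ restricts to a symmetric monoidal functor $(\Gamma_\p\T)^d\to\Ver_q$ which kills no non-zero object.
\end{proposition}

\begin{proof}
By \cite[Proposition~2.2]{MS25}, the object $X$ is dualizable if and only if $-\otimes X$ preserves $(\Gamma_\p\T)^c$. This can be tested on any one non-zero compact object, such as $\kappa(\p)$ or $E$. So \ref{item:d-dual} and \ref{item:d-compact} are both equivalent to the compactness of
\[
E\otimes X\cong\rho_*(\St\otimes\St^\vee\otimes\rho X).
\]
If $\Psi_\p X$ has finite length, this object is compact by Lemma~\ref{lemma:compact} and Corollary~\ref{cor:ideal}\ref{item:tilting}. Conversely, if $X$ is dualizable, then $X\otimes\rho_*(\St\otimes V^{\otimes j})$ is compact for all $j$. Lemma~\ref{lemma:compact} then shows that $\sHom(\St\otimes V^{\otimes j},\rho X)$ is finite dimensional. So $\Psi_\p X$ has finite length.

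For any $Z\in\T$, taking Tate cohomology and using Theorem~\ref{thm:kunneth} shows that $E\otimes Z=0$ if and only if $\Psi_\p Z=0$. The cones of the maps $k\to k_\p\leftarrow\Gamma_\p k$ are killed by $E$, so $\Phi_\p$ preserves the unit of $\Gamma_\p\T$. No non-zero object of $\Gamma_\p\T$ is killed by $E$, since $E$ generates $(\Gamma_\p\T)^c$ as a thick tensor ideal.
\end{proof}

\subsection{Growth of tensor powers}

For a finite dimensional module $M$, put $\phi_\p(M)=\FP\Phi_\p(M)$.

\begin{theorem}\label{thm:growth}
If $M$ is a finite dimensional non-projective $kG$-module, then $\p\mapsto\phi_\p(M)$ takes finitely many values, and the largest of them is $\gamma_G(M)$.
\end{theorem}

\begin{proof}
Any finite dimensional $\bar KU$-module $L$ has a filtration by trivial modules. Since $\Psi$ is homological,
\[
\FP\Phi L\le\FP\Psi L\le\FP A\cdot\dim L.
\]
Hence $\phi_\p(M)^m\le\FP A\cdot\dim\core(M^{\otimes m})$ for all $m$, which gives $\phi_\p(M)\le\gamma_G(M)$. Only finitely many $q$ occur, and in each $\Ver_q$ the function $\FP$ takes finitely many values below a given bound. So the maximum exists.

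Fix a real number $\lambda>\max_\p\phi_\p(M)$. For $x,z\in\T^c$ put
\[
h_m(x,z)=\dim_k\sHom(x,M^{\otimes m}\otimes z).
\]
Let $\cat{J}\subset\T^c$ consist of those $z$ such that $h_m(x,z)=O(\lambda^m)$ for each fixed $x$. This is a thick tensor ideal, so $\cat{J}=\T^c_W$ for a specialization closed subset $W$. We claim that $W=\Proj R$.

Otherwise, choose $\p$ maximal in the complement of $W$. Let $Z$ be its closure and put $Z'=Z\setminus\{\p\}$, so that $Z'\subset W$. Localization at $\p$ identifies $\Gamma_\p\T$ with $\Loc(\T^c_Z)/\Loc(\T^c_{Z'})$. By \cite[Theorem~2.1]{Nee96}, the functor $\T^c_Z/\T^c_{Z'}\to(\Gamma_\p\T)^c$ is fully faithful and dense, so its image contains $e\oplus\Sigma e$ for every $e$. Choose $z_i\in\T^c_Z$ with $(z_i)_\p\cong e_i\oplus\Sigma e_i$.

By Proposition~\ref{prop:finite-family}, the objects $M\otimes z_i$ and $\bigoplus_jz_j^{\,a_{ij}}$ are isomorphic in $\T^c_Z/\T^c_{Z'}$. They are therefore joined by a roof of two maps whose cones lie in $\T^c_{Z'}\subset\cat{J}$. For fixed $x$, it follows that
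\[
h_{m+1}(x,z_i)=\sum_ja_{ij}\,h_m(x,z_j)+O(\lambda^m).
\]
The positive numbers $d_i=\FP T(i)$ satisfy $\sum_ja_{ij}d_j=\phi_\p(M)\,d_i$. So the numbers $b_m=\max_ih_m(x,z_i)/d_i$ satisfy
\[
b_{m+1}\le\phi_\p(M)\,b_m+C\lambda^m
\]
for some constant $C$. As $\phi_\p(M)<\lambda$, we obtain $b_m=O(\lambda^m)$, and hence $z_i\in\cat{J}$. But $(z_i)_\p\ne0$ and $\p\notin W$. This contradiction proves the claim.

In particular, $k\in\cat{J}$. For a simple module $L$ we have
\[
\sHom(L,M^{\otimes m})=\Hom_{kG}(L,\core(M^{\otimes m})).
\]
So the socle of $\core(M^{\otimes m})$ has dimension $O(\lambda^m)$. The same is then true of its injective hull, which contains $\core(M^{\otimes m})$. Thus $\gamma_G(M)\le\lambda$.
\end{proof}

\begin{corollary}\label{cor:growth}
Statements (a), (b) and (c) of Theorem~\ref{main:growth} hold.
\end{corollary}

\begin{proof}
Every $q$ in Construction~\ref{constr:general} divides $p^N$, so (a) follows from \ref{V:dim}. Part (b) follows from $\phi_\p(M\otimes M^\vee)=\phi_\p(M)^2$.

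By Theorem~\ref{thm:growth}, the number $\gamma=\gamma_G(M)$ is the spectral radius of a non-negative integer matrix, and by (a) it is totally real. If $1<\gamma<2$, Kronecker's theorem gives $\gamma=2\cos(\pi/m)$ with $m\ge4$. The field $\mathbb{Q}(\cos(\pi/m))$ has conductor $m$ if $m$ is odd, and $2m$ if $m$ is even. It is contained in $\mathbb{Q}(\cos(\pi/p^N))$, so $m$ divides $p^N$. This is (c).
\end{proof}

\subsection{Case study: the Klein four-group}

For $n=1$ we have $\St=k$ and $\Ver_p$ is semisimple. In that case $\Phi$ is the semisimplification of the stable module category of a cyclic group of order $p$. The first case beyond this is the following.

\begin{example}
Let $k$ be algebraically closed of characteristic $2$ and let $G=(\mathbb{Z}/2)^2$, so that $\Proj R=\mathbb{P}^1$. The three $\mathbb{F}_2$-rational points come from subgroups of order $2$. Every other closed point $\p$ is the Steinberg point of an embedding $G\subset\Ga$, and $\St=V$ is a two-dimensional module supported at $\p$.

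The category $\Ver_4$ has simple objects $\one$ and $V$, with projective covers $V\otimes V$ and $V$. The algebra $\Sym V$ has components $\one,V,\one$ in degrees $0,1,2$. Its modules form the homological residue field at $\p$, by Theorem~\ref{thm:residue-field}.

The injective hull of the unit is $V\otimes V\otimes\Sym V$. So the residue object $\kappa(\p)$ is the four-dimensional module $V\otimes V$, and not the module $V$ coinduced from the $\pi$-point. Since $\Phi_{\p'}(V)=0$ for $\p'\ne\p$, Theorem~\ref{thm:growth} gives $\gamma_G(V)=\FP V=\sqrt2$.
\end{example}

\end{document}
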